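\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[definition]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title[Long cycles in polytope and manifold graphs]{Long cycles in \\ polytope graphs and manifold graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study lower bounds for the length of a longest cycle in the graph of a convex
polytope or a triangulated manifold. The main result is:
\emph{For every $d\ge3$ there is $c_d>0$ such that the graph of every $d$-polytope
with $n$ vertices has a cycle of length at least $n^{c_d}$.}
The same holds for triangulated closed manifolds of dimension at least two, with an exponent
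that does not depend on the topology.

This extends to all dimensions the polynomial bound of Jackson and Wormald (1992) for
$3$-polytopes. The proof is an induction over vertex links. It rests on a
local-to-global theorem for a class of graphs that we call {\em locally long}.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a convex $d$-polytope with $n$ vertices. The vertices and edges of $P$ form
its {\em graph}. How long a cycle must this graph contain?

The question goes back to Gr\"unbaum and Motzkin \cite{GM} and to Moon and Moser \cite{MM},
who constructed polytopes in which all paths have length $O(n^{\gamma})$ with $\gamma<1$;
see also \cite[Section 17.1]{Gr}. In the terminology of Gr\"unbaum and Walther \cite{GW},
the problem is to find the {\em shortness exponent} of the class of $d$-polytopes, and first of
all to decide whether it is positive. For $d=3$, Jackson and Wormald \cite{JW1} proved
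that it is, and Chen and Yu \cite{CY} showed that it equals $\log_3 2$, as Moon and Moser had
conjectured.

Polynomial lower bounds are also known for $3$-connected graphs of bounded degree \cite{JW2},
on a fixed surface \cite{BMT}, and without a $K_{3,t}$-minor for fixed $t$ \cite{CYZ}.
None of these results covers the $d$-polytopes for any $d\ge4$, since their graphs include
all large complete graphs. Pineda-Villavicencio \cite{PV} recently showed that in these dimensions no
amount of connectivity forces a Hamiltonian path. To our knowledge, no
lower bound of the form $n^c$ has been known for any $d\ge4$.
We prove such a bound in every dimension.

\begin{theorem}\label{main}
There is an absolute constant $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item[(i)] The graph of a $d$-polytope with $n$ vertices, $d\ge3$, has a cycle of length at
least $n^{\varepsilon^{d-2}}$.
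\item[(ii)] The graph of a $d$-dimensional normal simplicial pseudomanifold with $n$ vertices,
$d\ge2$, has a cycle of length at least $n^{\varepsilon^{d-1}}$.
\end{enumerate}
\end{theorem}

Part (ii) includes all triangulated closed connected manifolds. For surfaces, the bound is
independent of the genus. The exponents must tend to zero with $d$ (Example \ref{ex:klee}).
We do not determine their best values.

The plan of the proof comes from the work of Bj\"orner and Vorwerk \cite{BV} on the
connectivity of manifold graphs. They find paths in the link of a vertex by induction on the
dimension, and then pass from links to the whole graph by a local criterion of Liu \cite{Liu}.
Here too the links supply the paths. What we need in place of Liu's criterion is a
local criterion for long cycles. Call a graph $G$ {\em locally $\alpha$-long} if, for every vertex $z$ and
every set $U$ of neighbors of $z$, some path in $G-z$ contains at least $|U|^\alpha$ vertices of $U$.

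\begin{theorem}\label{local}
There is an absolute constant $\varepsilon\in(0,1)$ such that the following holds for
$0<\alpha\le1$. If $G$ is $3$-connected and locally $\alpha$-long, and $T$ is a set of at least
three vertices, then some cycle of $G$ contains at least $|T|^{\varepsilon\alpha}$ vertices of $T$.
\end{theorem}

As in \cite{JW2,CYZ}, we repeatedly delete vertices and decompose the remainder into
$3$-connected parts. Our deleted sets are optimal cycles, and they form a hierarchy in which the
number of vertices of $T$ on the cycles is at least halved at each step. The work lies in showing that
this hierarchy has polynomial size.

\section{Preliminaries}

This section fixes terminology and gathers the tools that will be used.

\subsection{Polytopes and simplicial complexes}

See \cite{Gr} for polytopes. The graph of a $d$-polytope is $d$-connected \cite{Bal}.

\begin{lemma}\label{figure}
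Let $z$ be a vertex of a polytope $P$ with graph $G$. Then $G-z$ contains a subdivision of the
graph of the vertex figure $P/z$, whose branch vertices are the neighbors of $z$.
\end{lemma}

\begin{proof}
The vertices and edges of $P/z$ correspond to the edges and $2$-faces of $P$ at $z$. Represent each such
$2$-face by its boundary cycle with $z$ removed. The inner vertices of this path are not adjacent to $z$.
Two of the $2$-faces meet only in $z$ or in an edge at $z$, so the paths are internally disjoint.
\end{proof}

A {\em normal $d$-pseudomanifold} is a finite connected pure $d$-dimensional simplicial complex in
which each $(d-1)$-face lies in exactly two facets and all links of dimension at least one are
connected. For $d=1$ it is a cycle. For $d\ge2$ its vertex links are normal
$(d-1)$-pseudomanifolds. Its graph is $(d+1)$-connected \cite{Bar}.

\subsection{Graph theory}

We follow \cite{Di}, and use Menger's theorem and its fan version without comment.
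We write $N(U)$ for the set of vertices outside $U$ with a neighbor in $U$. Two sets of vertices
are {\em separated} if they are disjoint and no edge joins them. An {\em ear} of a cycle $C$
is a path of length at least two that meets $C$ exactly in its two ends.

We quote two theorems. The first is the covering form of a result of Bondy and Locke \cite{BL}.

\begin{theorem}[Locke \cite{Lo}, case $k=3$]\label{locke}
For every path in a $3$-connected graph there are ten cycles, not necessarily distinct, that together
cover each edge of the path at least four times.
\end{theorem}

An {\em $A$-path} is a path with distinct ends in $A$ and no inner vertex in $A$.

\begin{theorem}[Chudnovsky et al.\ \cite{CGGGLS}]\label{apaths}
Let $A$ be a set of vertices and $F$ a set of edges of a graph. If there are at most $k$ disjoint
$A$-paths that each contain an edge of $F$, then some set of at most $2k$ vertices meets all
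$A$-paths that contain an edge of $F$.
\end{theorem}

This is the theorem on non-zero $A$-paths, applied with the edges of $F$ labelled by a basis of
$(\mathbb{Z}/2)^F$ and all other edges labelled by zero. The next two lemmas are standard.

\begin{lemma}\label{half}
Let $p\ne q$ be vertices of a $2$-connected graph, and let $Y$ be a set of vertices lying on a
common cycle, for instance a single vertex. Then some $p$--$q$ path contains at least half of $Y$.
\end{lemma}

\begin{proof}
Join $p$ and $q$ to the cycle by two disjoint paths, and use the better of the two arcs between their ends.
\end{proof}

\begin{lemma}\label{zigzag}
If a cycle has more than $m^3$ disjoint ears, where $m\ge1$, then some path in the union of the cycle
and the ears contains more than $m$ of the ears.
\end{lemma}

\begin{proof}
Cut the cycle open, so that each ear spans an interval. If more than $m$ intervals are disjoint,
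traverse their ears in order. Otherwise more than $m^2$ intervals share a point. By the
Erd\H{o}s--Szekeres theorem, more than $m$ of these are pairwise nested or pairwise crossing. Traverse their
ears in the order of their left ends, in alternating directions.
\end{proof}

\subsection{Cores, branches and bags}\label{sec:bags}

Let $W$ be a set of vertices of a graph $\Gamma$ such that each component of $\Gamma-W$ has at most
two neighbors. The {\em torso} of $W$ is obtained from $\Gamma[W]$ by joining any two vertices that are
the neighbors of one such component. We call $W$ a {\em core} of $\Gamma$ if the torso is
$3$-connected. Paths and cycles of the torso lift to $\Gamma$, and disjoint paths have disjoint lifts.
Conversely, a path of $\Gamma$, or a cycle with at least three vertices in $W$, induces a path or a cycle
of the torso.

We need a rooted form of Tutte's decomposition \cite{Tu}. Call a connected set $R$ of vertices
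a {\em branch} of $\Gamma$ if $Z=N_\Gamma(R)$ has at most two vertices and, in case there are two, they are
joined by a path avoiding $R$. For a branch $R$ choose a {\em bag} $W$, with
$Z\subsetneq W\subseteq R\cup Z$, such that each component of $\Gamma[R\setminus W]$ has at most
two neighbors, as follows.
\begin{itemize}
\item If $|Z|\le1$, let $W=Z\cup\{v\}$, where $v\in R$ is adjacent to the vertex of $Z$ if there is one.
\item If $|Z|=2$, let $W$ be minimal under inclusion.
\end{itemize}
The vertices of $W\setminus Z$ are called {\em new} in $W$.

\begin{lemma}\label{tutte}
Either $W$ has only one new vertex, or $|Z|=2$ and $W$ is a core of $\Gamma$. Every component $D$ of
$\Gamma[R\setminus W]$ is a branch.
\end{lemma}

\begin{proof}
Suppose that $W$ has at least two new vertices. Then $|Z|=2$, and $Z$ is an edge of the torso.
If a set $\Sigma$ of at most two vertices disconnects the torso, let $U$ be a component that avoids $Z$.
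Each component of $\Gamma[R\setminus(W\setminus U)]$ has at most two neighbors, so minimality gives
$W\setminus U=Z$. But then $\Sigma=Z$ and $U$ is the only component, a contradiction.
So $W$ is a core.

Now let $D$ have two neighbors. We must join them by a path avoiding $D$. If $W$ is a core, lift a path of
the torso that avoids the edge between them. Otherwise $N_\Gamma(D)=\{z,v\}$, where $v$ is the new vertex and
$z\in Z$. If $|Z|=1$, then $zv$ is an edge. If $Z=\{z,z'\}$, go from $v$ to $z'$ through $R\setminus D$, and then
to $z$ avoiding $R$.
\end{proof}

Start with the components of $\Gamma$ and apply this construction recursively. The resulting
branches and their bags form a {\em decomposition} of $\Gamma$. Any two of its branches are nested or separated,
and every vertex is new in exactly one bag.

\section{Locally long graphs}

We now look more closely at the local condition, and derive the one consequence of it that the proof uses.

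\begin{definition}
Let $0<\alpha\le1$. A graph $G$ is {\em locally $\alpha$-long} if, for every vertex $z$ and every nonempty
$U\subseteq N(z)$, some path in $G-z$ contains at least $|U|^\alpha$ vertices of $U$.
\end{definition}

\begin{example}
A connected graph in which each neighborhood has a Hamiltonian cycle is locally $1$-long. It is $3$-connected
by Liu's criterion, so Theorem \ref{local} applies to it.
A $3$-connected graph of maximum degree $D$ is locally $(1/\log_2D)$-long. Hence Theorem \ref{local}
also recovers the bound $n^{\Omega(1/\log D)}$ of \cite{JW2}.
\end{example}

\begin{example}
Cycles in $K_{3,n}$ have length at most six, so a local condition is needed. Ours is essentially
necessary. If every set $T$ of at least three vertices in a $3$-connected graph has $|T|^\alpha$ of
its vertices on a cycle, then the graph is locally $\alpha$-long: take $T=U$ and open the cycle,
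at $z$ if it contains $z$.
\end{example}

\begin{lemma}\label{hub}
Let $G$ be locally $\alpha$-long and $S\subseteq V(G)$. Let $O_1,\dots,O_M$ be disjoint subsets of
$V(G)\setminus S$, each with a neighbor in $S$. If no path in $G-S$ meets more than $m$ of them, then
$M\le|S|\,(m|S|)^{1/\alpha}$.
\end{lemma}

\begin{proof}
Some $z\in S$ has a neighbor in at least $M/|S|$ of the sets. Some path in $G-z$ therefore meets at least
$(M/|S|)^\alpha$ of them. Deleting $S$ cuts this path into at most $|S|$ subpaths.
\end{proof}

We shall apply the lemma to sets with the property that a path meeting one of them can be diverted
through a given subgraph. They are constructed as follows.

A {\em piece} is a subgraph $K$ of $G$ that is a single vertex or is $2$-connected. Let $U$ be a set of vertices
containing $V(K)$, and let $S$ be a set disjoint from $V(K)$. Choose a largest family of disjoint paths in
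$G-S$ from $K$ to $V(G)\setminus U$, each meeting these two sets only in its ends. Choose a set $\Sigma$
of the same size that meets all paths from $K$ to $V(G)\setminus U$ in $G-S$.
(If $K$ is a single vertex, the paths are allowed to share it, and $\Sigma$ is chosen to avoid it.)
Each $\sigma\in\Sigma$ lies on one path of the family. The part of that path from $K$ to $\sigma$ is the
{\em leg} of $\sigma$.

\begin{definition}
The {\em cell} of $K$, relative to $U$ and $S$, is the union $O$ of the components of $G-S-\Sigma$ that meet $K$.
It is {\em exposed} if it has a neighbor in $S$.
\end{definition}

Clearly $O\subseteq U$, $N(O)\subseteq S\cup\Sigma$, $\Sigma\subseteq U\cup N(U)$ and
$V(K)\subseteq O\cup\Sigma$. Every leg lies in $O$, except for its end in $\Sigma$. Two consequences will be used.

\begin{itemize}
\item[(C1)] If $O$ is not exposed, then $\Sigma$ meets every path of $G$ from $K$ to $V(G)\setminus U$.
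\item[(C2)] Suppose that a path in $G-S$ meets $O$ and has its ends outside $O$. The vertex before its first
vertex in $O$ and the vertex after its last are distinct members of $\Sigma$. Replacing the part between them
by their legs gives two disjoint paths from the ends to $K$. (They share their last vertex if $K$ is a single vertex.)
\end{itemize}

\section{A hierarchy of cycles}\label{sec:hier}

In this section and the next, $G$ is $3$-connected and locally $\alpha$-long, and $T$ is a set of at
least three vertices. Let $L$ be the largest number of vertices of $T$ on a cycle. Our aim is the bound
$|T|\le L^{O(1/\alpha)}$. All implied constants are absolute, and expressions raised to a power $O(1)$ or
$O(1/\alpha)$ are always at least $2$.

We define a rooted tree of {\em nodes}. A node $A$ consists of
\begin{itemize}
\item an induced subgraph $\Gamma_A$ of $G$,
\item a branch $R_A$ of $\Gamma_A$, with neighborhood $Z_A$ in $\Gamma_A$,
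\item a core $W_A\subseteq R_A\cup Z_A$ of $\Gamma_A$, and
\item a set $X_A\subseteq T\cap W_A\cap R_A$ with $|X_A|\ge3$.
\end{itemize}
The root has $\Gamma_A=G$, $R_A=W_A=V(G)$ and $X_A=T$.

Given $A$, choose a cycle $C_A$ in $\Gamma_A$ with as many vertices of $X_A$ as possible, and let $L_A$ be
their number. Any three vertices of a $3$-connected graph lie on a cycle, so $L_A\ge3$. Put
\[
\Gamma'_A=G[R_A\setminus V(C_A)],
\]
and fix a decomposition of $\Gamma'_A$. Each bag $W$ with at least three new vertices in $X_A$ gives a child $B$ of $A$:
we let $\Gamma_B=\Gamma'_A$, let $R_B$ be the branch of $W$, let $W_B=W$, and let $X_B$ be the set of new vertices of $W$ in
$X_A$. The members of $X_A$ that lie in no such $X_B$ are called {\em terminal} at $A$. Note that
every vertex of $\Gamma_A-V(\Gamma'_A)$ with a neighbor in $\Gamma'_A$ lies in $V(C_A)\cup Z_A$.

Let $K_A$ be the block of $\Gamma_A$ that contains $W_A$. It contains every $2$-connected subgraph of
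$\Gamma_A$ with two vertices in $X_A$. In particular it contains $C_A$, and $K_B\subseteq K_A$ for every
descendant $B$ of $A$.

\begin{lemma}\label{basic}
Let $A$ be a node, let $1\le\ell\le L_A$, and put $t=L_A/\ell$.
\begin{enumerate}
\item[(a)] Every path in $\Gamma_A$ has at most $\frac52L_A$ vertices in $X_A$.
\item[(b)] $L_B\le L_A/2$ for every child $B$ of $A$.
\item[(c)] If $K\subseteq\Gamma'_A$ is $2$-connected and has a cycle with at least $\ell$ vertices in $X_A$, then
$\Gamma_A$ has at most $2t$ disjoint paths from $K$ to $C_A$.
\item[(d)] Let $P_1,\dots,P_k$ be disjoint ears of $C_A$ in $\Gamma_A$. Let $E_1,\dots,E_k$ be subsets of $V(\Gamma'_A)$, any two
equal or disjoint, such that $E_i$ meets $P_i$ and meets at most $s$ of the ears in all. Suppose that each $P_i$ can
be replaced by an ear on vertices from $V(P_i)\cup E_i$ that has at least $\ell/2$ inner vertices in $X_A$. Then $k\le(2s+1)(5t)^3$.
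\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Theorem \ref{locke} to the induced path in the torso of $W_A$, and lift the ten cycles.

(b) The cycles $C_A$ and $C_B$ are disjoint, and each has at least three vertices in $W_A$. So they are joined in $\Gamma_A$
by three disjoint paths. Any two of these paths lie on a cycle that uses, in each of $C_A$ and $C_B$, the arc through the
end of the third path. These three cycles cover each vertex of $C_A\cup C_B$ at least twice. Hence
$3L_A\ge2(L_A+L_B)$.

(c) We may assume that there are at least two paths, and that they meet $K$ and $C_A$ only in their ends. They divide $C_A$
into arcs. By Lemma \ref{half}, each arc can be replaced by an ear through $K$ with at least $\ell/2$ inner vertices in $X_A$.
By the choice of $C_A$, each arc itself has at least $\ell/2$ inner vertices in $X_A$.

(d) Join distinct indices $i$ and $j$ if $P_i$ meets $E_j$ or $P_j$ meets $E_i$. This graph has at most $sk$ edges, so it has an independent set of size at
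least $k/(2s+1)$. The replacement ears for this set are disjoint. By (a), no path contains more than $5t$ of them.
Now apply Lemma \ref{zigzag}.
\end{proof}

By (b), the tree has depth at most $\log_2L$.

The graph $\Gamma_A$ need not be locally long. We measure how much paths of $G$ can gain by leaving it. Let $S_A$ be a smallest
set of vertices that meets every path in $G$ from $K_A$ to $V(G)\setminus V(\Gamma_A)$, and put
\[
\beta_A=|S_A|.
\]
The root has $\beta_A=0$. Every component of $G-S_A$ that meets $K_A$ is contained in $\Gamma_A$.

\begin{lemma}\label{beta}
Let $B$ be a proper descendant of $A$. Then $G-S_A$ has at most $6L_A/L_B$ disjoint paths from $K_B$ to
$V(G)\setminus V(\Gamma_B)$. In particular, $\beta_B\le\beta_A+6L_A/L_B$.
\end{lemma}

\begin{proof}
Let $A=A_0,\dots,A_k=B$ be the nodes from $A$ to $B$. Stop each path at its first vertex $y$ outside $\Gamma_B$.
The path lies in $\Gamma_A$, so $y\in V(\Gamma_{A_i})\setminus V(\Gamma'_{A_i})$ for some $i<k$. Thus
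$y\in V(C_{A_i})\cup Z_{A_i}$. By Lemma \ref{basic}(c), at most $2L_{A_i}/L_B+2\le3L_{A_i}/L_B$ paths have a given index $i$.
Sum over $i$, using Lemma \ref{basic}(b).
\end{proof}

\section{The size of the hierarchy}

The goal of this section is to prove Theorem \ref{local}. We first bound the number of children of a node $A$.
That bound involves $\beta_A$, which can be large, so it cannot simply be multiplied over all levels. We then show that
few descendants of $A$ can inherit a large value of $\beta$ from $A$.

Consider a bag $W$ in the decomposition of $\Gamma'_A$. We say that $W$ {\em carries weight $1$} if it has a new vertex in $X_A$. For
$\ell\ge2$, it {\em carries weight $\ell$} if its branch contains a cycle through at least $\max(3,\ell)$ vertices of $X_A$ that are new in $W$.
The {\em $\ell$-rank} of such a bag is the number of bags that carry weight $\ell$ and have a strictly larger branch containing
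that of $W$. Distinct bags that carry weight $\ell$ and have the same $\ell$-rank have separated branches.

\begin{lemma}\label{rank}
Every $\ell$-rank is at most $10L_A/\ell$.
\end{lemma}

\begin{proof}
Follow the decomposition from a component of $\Gamma'_A$ down to the given bag. We grow two paths in $\Gamma'_A$, not
necessarily disjoint. On reaching a branch $R$ with nonempty neighborhood $Z$, both paths are to avoid $R$, and the set of
their last vertices is to be $Z$. At the start, both consist of the single vertex of the first bag.

Let $W$ be the bag of $R$, let $D$ be the next branch, and let $Z'$ be its neighborhood. We extend the paths inside
$R\setminus D$. Since $R$ is connected, $Z'$ contains a new vertex $x$ of $W$.

Suppose first that $x$ is the only new vertex. If $Z'=\{x\}$, extend both paths to $x$. If $Z'=\{z,x\}$, leave one path at $z$ and extend
the other to $x$, as in the proof of Lemma \ref{tutte}.

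Otherwise $Z=\{z_1,z_2\}$, and the torso $H$ of $W$ is $3$-connected. Choose the notation so that $z_2\notin Z'$.
If $W$ carries weight $\ell$, let $Y$ be a set of at least $\ell$ new vertices in $X_A$ witnessing this. If not, let $Y=\emptyset$.
Lemma \ref{half} gives a $z_2$--$x$ path in $H-z_1$ containing at least half of $Y$. There are three cases.
\begin{itemize}
\item If $Z'=\{z_1,x\}$, use this path at $z_2$, and leave the other path at $z_1$.
\item If $Z'=\{x\}$, use this path at $z_2$, and go from $z_1$ to $x$ in $H-z_2$.
\item If $Z'=\{x,x'\}$ with $x'$ new, use this path at $z_2$, but stop at $x'$ if its last edge is $x'x$.
Then go from $z_1$ to the remaining vertex of $Z'$ in $H-z_2$, avoiding the edge $xx'$.
\end{itemize}
In each case the extensions lift to $R\setminus D$, and together they contain at least half of $Y$.

So every bag of weight $\ell$ that we pass contributes at least $\ell/2$ further vertices of $X_A$ to the union of the two paths.
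By Lemma \ref{basic}(a), this union has at most $5L_A$ such vertices.
\end{proof}

\begin{lemma}\label{children}
Let $1\le\ell\le L_A/2$. The number of bags in the decomposition of $\Gamma'_A$ that carry weight $\ell$ is at most
$\bigl((\beta_A+2)L_A/\ell\bigr)^{O(1/\alpha)}$.
\end{lemma}

\begin{proof}
Put $t=L_A/\ell$ and $C=C_A$. By Lemma \ref{rank} it suffices to count the bags of one $\ell$-rank. Let $R_1,\dots,R_M$ be their
branches, which are separated. Let $K_i$ be a vertex or cycle in $R_i$ witnessing the weight. Then $K_i\subseteq K_A$.

\smallskip
{\em Step 1: a small set meeting all ears through the pieces.}
Let $F$ consist of the edges of the $K_i$ or, if $\ell=1$, of the edges of $\Gamma_A$ incident with them. Consider disjoint ears of $C$ in
$\Gamma_A$, each containing an edge of $F$. Each ear can be rerouted in some $K_i$ so that it has at least $\ell/2$ inner vertices in $X_A$.
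By Lemma \ref{basic}(c), each $K_i$ meets at most $2t$ of the ears. By Lemma \ref{basic}(d), there are $t^{O(1)}$ ears.

Theorem \ref{apaths} now gives a set of $t^{O(1)}$ vertices meeting all ears in $\Gamma_A$ that contain an edge of $F$.
Let $S$ be its union with $S_A\cup Z_A$. Discard the at most $|S|$ indices $i$ for which $R_i$ meets $S$.

\smallskip
{\em Step 2: grouping the pieces.}
Add to $G-S$ two adjacent vertices, both joined to all vertices of $C-S$. Let $J$ be the block containing the edge between them. It contains $C-S$.
No $K_i$ lies in $J$. Otherwise two disjoint paths from $K_i$ to the added vertices, stopped on reaching $C$, would give an ear in $G-S$
with an edge of $F$. This ear would lie in $\Gamma_A$, because it avoids $S_A$.

So $K_i$ has at most one vertex in $J$, and it meets exactly one component of $G-S-V(J)$. Each such component has at most one neighbor outside $S$.
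Hence it has a neighbor in $S$, since $G$ is $3$-connected, and a path in $G-S$ meets at most two such components. By Lemma \ref{hub}, their number is at most
$|S|(2|S|)^{1/\alpha}$.

\smallskip
{\em Step 3: counting within a group.}
Fix one of these components. Let $S'$ be $S$ together with its neighbor outside $S$, if it has one. Consider the indices $i$ for which $K_i$ meets the
component, and discard the one, if any, for which $R_i$ meets $S'$. Each remaining $R_i$ lies in the component. Its neighbors outside $S'$
therefore lie in $\Gamma'_A$, so there are at most two of them.

Let $O_i$ be the cell of $K_i$ relative to $R_i$ and $S'$, with separator $\Sigma_i$. Then $|\Sigma_i|\le2$. The cell is nonempty and avoids $C$, so it is
exposed, because $G$ is $3$-connected. No $\Sigma_i$ meets a cell, since the $R_i$ are separated.

A path in $G-S'$ that meets one of the cells lies in $\Gamma_A$. If it meets $O_i$ and has no end there, then it crosses $O_i$ exactly once, between
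the two vertices of $\Sigma_i$. By (C2) and Lemma \ref{half}, this crossing can be rerouted inside $O_i$ so that it contains at least $\ell/2$ vertices of
$X_A\cap V(K_i)$. We can do this in all such cells at once. By Lemma \ref{basic}(a), the path meets at most $5t+2$ cells. So by Lemma \ref{hub} there are at most
$|S'|\bigl((5t+2)|S'|\bigr)^{1/\alpha}$ cells.

\smallskip
Since $|S'|\le\beta_A+t^{O(1)}$, the product of the bounds in Steps 2 and 3 has the required form.
\end{proof}

For the next lemma, let $\ell_0>\dots>\ell_k$ be powers of two. Let $\cA_0,\dots,\cA_k$ be sets of nodes of depths $0,\dots,k$ such that
\begin{itemize}
\item the parent of each member of $\cA_{i+1}$ is in $\cA_i$,
\item $\ell_i\le L_B<2\ell_i$ for all $B\in\cA_i$, and
\item the branches $R_B$, $B\in\cA_i$, are pairwise separated.
\end{itemize}
We call such a sequence {\em regular}.

\begin{lemma}\label{jump}
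Let $\cA_0,\dots,\cA_k$ be regular, and let $A\in\cA_j$ with $j\le k-2$. Let $\cB\subseteq\cA_k$ be a set of descendants of $A$ with distinct parents,
such that $\beta_B>6L_A/L_B$ for all $B\in\cB$. Then
\[
|\cB|\le\bigl((\beta_A+2)\,\ell_j/\ell_k\bigr)^{O(1/\alpha)}.
\]
\end{lemma}

\begin{proof}
Put $S=S_A$. The graphs $\Gamma_B$, $B\in\cB$, are disjoint, because they lie in the branches of distinct members of $\cA_{k-1}$.
Discard the at most $\beta_A$ nodes $B$ for which $K_B$ meets $S$. For each other $B$, let $O_B$ be the cell of $K_B$ relative to $V(\Gamma_B)$ and $S$.
By Lemma \ref{beta}, its separator has at most $6L_A/L_B<\beta_B$ vertices. By (C1), all these cells are exposed. In view of Lemma \ref{hub}, it suffices
to show that a path in $G-S$ meets at most $(\ell_j/\ell_k)^{O(1)}$ of them. Any such path that meets a cell lies in $\Gamma_A$.

The {\em cells of} a node $D$ are the $O_B$ with $B$ a descendant of $D$. For $j\le i\le k-1$, let $g_i$ be the largest number of cells of a single node
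$D\in\cA_i$ that are met by a path in $\Gamma_D-S$. Then $g_{k-1}\le1$. We shall prove that, for $j\le i\le k-2$,
\begin{equation}\label{eq:g}
g_i\le t^{O(1)}g_{i+1},\qquad\text{where } t=2\ell_i/\ell_{i+2}.
\end{equation}
The product of these values of $t$ is at most $(\ell_j/\ell_k)^3$, so the lemma will follow.

Fix $D\in\cA_i$ and a path $\pi$ in $\Gamma_D-S$. Call the maximal subpaths of $\pi$ in $\Gamma'_D$ its {\em strands}. A vertex that precedes or follows a strand
on $\pi$ lies in $V(C_D)\cup Z_D$. For a child $F\in\cA_{i+1}$ of $D$, let $E_F$ be the union of the cells of $F$ and the sets $V(K_{F'})$,
where $F'\in\cA_{i+2}$ is a child of $F$. Then $E_F\subseteq R_F$.

\smallskip
{\em Claim 1. At most $2t+3$ strands meet $E_F$.}

All but at most three strands are preceded by a vertex of $C_D$. For each such strand that meets $E_F$, follow $\pi$ from that vertex to the first vertex in $E_F$.
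If this first vertex lies in a cell, its predecessor lies in the separator of the cell, and we replace the last edge by the leg of the predecessor.
Distinct separator vertices have disjoint legs. So we obtain disjoint paths in $\Gamma_D$ from $C_D$ to $K_F$. Now apply Lemma \ref{basic}(c).

\smallskip
{\em Claim 2. Suppose that a subpath of $\pi$ has its ends outside $R_F$ and meets a cell of $F$. Then it can be replaced by a path with the same ends that uses
only its own vertices and $E_F$, and has at least $\ell_{i+2}/2$ vertices in $X_D\cap R_F$.}

Let $O_B$ be the cell, and let $F'$ be the child of $F$ that is $B$ or an ancestor of $B$. By (C2), there are two disjoint paths from the ends to
$K_B\subseteq K_{F'}$. Stop them at their first vertices in $K_{F'}$, and join them by Lemma \ref{half}, applied to the cycle $C_{F'}$.

\smallskip
{\em Claim 3. A strand meets cells of at most $5t+2$ children $F$.}

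At most two of the branches $R_F$ contain an end of the strand. Any other branch that it meets is crossed exactly once, between the two vertices of $Z_F$.
Reroute all these crossings by Claim 2, and apply Lemma \ref{basic}(a).

\smallskip
Now let $N$ be the number of children $F$ with a cell that is met by $\pi$. By Claim 3, we can assign distinct strands to at least $N/(5t+2)$ of these children, so that
each strand meets a cell of its child. All but at most six strands are both preceded and followed by vertices of $C_D$, and so extend to ears of $C_D$.
Taking every second one along $\pi$ makes the ears disjoint. By Claims 1 and 2, Lemma \ref{basic}(d) applies to these ears and the sets $E_F$, with
$s=2t+3$ and $\ell=\ell_{i+2}$. Hence $N\le t^{O(1)}$.

For each of the $N$ children $F$, at most $2t+3$ strands meet its cells. Each of these strands is a path in $\Gamma_F-S$, and so meets at most $g_{i+1}$ cells of $F$.
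This proves \eqref{eq:g}.
\end{proof}

It remains to combine the two counts.

\begin{proof}[Proof of Theorem \ref{local}]
Each $x\in T$ determines a chain of nodes $A_0,\dots,A_h$, from the root to the node at which $x$ is terminal. Here $h\le\log_2L$.
Write $L_k$ and $\beta_k$ for $L_{A_k}$ and $\beta_{A_k}$. We attach three kinds of data to $x$.

\smallskip
{\em Scales.} Let $\ell_k$ be the power of two with $\ell_k\le L_k<2\ell_k$. Then $\ell_0>\dots>\ell_h\ge2$. Put $\ell_{h+1}=1$ and $\ell_{-1}=\ell_0$.

\smallskip
{\em Ranks.} For $1\le k\le h$, the bag $W_{A_k}$ in the decomposition of $\Gamma'_{A_{k-1}}$ carries weight $\ell_{k+1}$. This is witnessed by $C_{A_{k+1}}$, or by $x$ if $k=h$.
Record its $\ell_{k+1}$-rank. By Lemma \ref{rank}, it is less than $20\ell_{k-1}/\ell_{k+1}$.

\smallskip
{\em Anchors.} For $1\le k\le h$, let $j(k)$ be the least $j\ge0$ such that $j=k-1$ or $\beta_k>6L_j/L_k$. By the minimality of $j(k)$, or by Lemma \ref{beta} if $j(k)=0$,
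\begin{equation}\label{eq:beta}
\beta_k+2\le14\,\ell_{j(k)-1}/\ell_k .
\end{equation}
With $j(0)=0$ this also holds for $k=0$. Record the sequence $h=k_0>k_1>\dots>k_m=0$ defined by $k_{i+1}=j(k_i)$, and put $k_{m+1}=0$.

\smallskip
There are at most $L$ possible sequences of scales. Given the scales, there are at most $20^hL^2$ sequences of ranks and $2^h$ sequences of anchors.
So the data take only $L^{O(1)}$ values. It suffices to bound the number of $x\in T$ with one fixed value.

Let $\cA_k$ be the set of nodes of depth $k$ on the chains of these $x$. Siblings in $\cA_k$ have the same rank, so their branches are separated.
By induction on $k$, the sequence $\cA_0,\dots,\cA_h$ is regular.

Let $k=k_i$ and $j=k_{i+1}$, where $i<m$, and let $A\in\cA_j$. We claim that $A$ has at most
\begin{equation}\label{eq:step}
\bigl((\beta_A+2)\,\ell_j/\ell_{k+1}\bigr)^{O(1/\alpha)}
\end{equation}
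descendants in $\cA_k$. If $j=k-1$, this is Lemma \ref{children} with $\ell=\ell_{k+1}$. If $j\le k-2$, then every such descendant $B$ has
$\beta_B>6L_A/L_B$, so Lemma \ref{jump} bounds the number of their parents. Each parent $D$ has $\beta_D\le\beta_A+6L_A/L_D$ by Lemma \ref{beta}.
So Lemma \ref{children} bounds the number of its children in $\cA_k$ by an expression of the form \eqref{eq:step}. The claim follows.

Combining \eqref{eq:step} with \eqref{eq:beta} gives
\[
|\cA_h|\le\prod_{i=0}^{m-1}\left(\frac{14\,\ell_{k_{i+2}-1}}{\ell_{k_i+1}}\right)^{O(1/\alpha)} .
\]
Write each fraction as a product of ratios $\ell_s/\ell_{s+1}$. A given ratio occurs in the $i$th factor only if $k_{i+2}-1\le s\le k_i$, and this
holds for at most four values of $i$. Hence
\[
|\cA_h|\le(14^hL^4)^{O(1/\alpha)}=L^{O(1/\alpha)}.
\]

Finally, let $A\in\cA_h$. A vertex that is terminal at $A$ either lies on $C_A$, or is new in a bag that has one or two new vertices in $X_A$.
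We have $\beta_A\le2L$ by Lemma \ref{beta}. So Lemma \ref{children} with $\ell=1$ shows that at most $L^{O(1/\alpha)}$ vertices are terminal at $A$.
Altogether $|T|\le L^{O(1/\alpha)}$, as required.
\end{proof}

\section{Polytopes and manifolds}

Theorem \ref{main} is the case of the following statement in which $T$ is the set of all vertices. The stronger form is needed for the induction.

\begin{theorem}
Let $\varepsilon$ be as in Theorem \ref{local}, and let $r\ge0$. Let $G$ be the graph of an $(r+2)$-polytope or of a normal $(r+1)$-pseudomanifold.
For every set $T$ of at least three vertices, some cycle of $G$ contains at least $|T|^{\varepsilon^r}$ vertices of $T$.
\end{theorem}

\begin{proof}
We argue by induction on $r$. For $r=0$ the graph is a cycle.

Let $r\ge1$. Then $G$ is $3$-connected. Let $z$ be a vertex, and let $G_z$ be the graph of its vertex figure or of its link. The graph $G-z$ contains a
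subdivision of $G_z$ with branch vertices $N(z)$. For polytopes this is Lemma \ref{figure}, and for pseudomanifolds $G_z$ is itself a subgraph.

Let $U\subseteq N(z)$ be nonempty. If $|U|\ge3$, the induction hypothesis gives a cycle of $G_z$, and hence a path in $G-z$, with at least
$|U|^{\varepsilon^{r-1}}$ vertices of $U$. If $|U|\le2$, then all of $U$ lies on a path in $G-z$. Thus $G$ is locally $\varepsilon^{r-1}$-long, and Theorem \ref{local}
completes the proof.
\end{proof}

The following classical example shows that the exponent has to depend on the dimension.

\begin{example}\label{ex:klee}
Let $d\ge4$. Stack a new vertex on each facet of the cyclic $d$-polytope with $m$ vertices. The resulting simplicial polytope has
$n=\Theta(m^{\lfloor d/2\rfloor})$ vertices. No two new vertices are adjacent, so every cycle has length at most $2m$.
The shortness exponent of $d$-polytopes therefore lies between $\varepsilon^{d-2}$ and $1/\lfloor d/2\rfloor$. Its exact value remains open.
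\end{example}

\end{document}
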